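\documentclass[a4paper,british]{amsart}
\usepackage{amssymb,babel}
\usepackage[utf8]{inputenc}
\usepackage[arrow,matrix]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\trdeg}{trdeg}

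\title[Semiconjugacies of polarised endomorphisms]{Finiteness of semiconjugacies, commuting maps, and maximal covers of polarised endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Algebraic relations between two dynamical systems $f$ and $g$ are governed by the functional equation $\pi\circ f=g\circ\pi$. Any solution $\pi$ gives rise to infinitely many others, by composition with the iterates of $f$. This leads to a basic problem.
\begin{quote}
Apart from this source of solutions, is a given endomorphism related to only finitely many others, and in only finitely many ways?
\end{quote}

On the projective line, the problem goes back to Ritt's work on commuting rational functions, \cite{Rit23}. After the polynomial case had been analysed by Medvedev and Scanlon, \cite{MS14}, Pakovich proved finiteness for all rational functions other than power, Chebyshev and Latt\`es maps, \cite{Pak16,Pak19,Pak20}. To our knowledge, the problem has been open in every higher dimension.

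We prove the corresponding theorem for polarised endomorphisms of normal projective varieties of any dimension, with no restriction on the singularities. There is one new kind of exception, which cannot occur on a curve: endomorphisms that preserve a fibration. The theorem has consequences for commuting maps and for invariant subvarieties of products, and it yields a characterisation of Latt\`es maps.

\subsection{The finiteness theorem}

\begin{defn}[Systems and semiconjugacies]
A \emph{system} $(X,f)$ is a complex projective variety with a dominant rational self-map. It is \emph{polarised} if $X$ is normal and of positive dimension, $f$ is a morphism, and $f^*H\sim qH$ for an ample Cartier divisor $H$ and an integer $q\geq 2$. A \emph{semiconjugacy} from $(X,f)$ to $(Y,g)$ is a dominant, generically finite rational map $\pi:X\dashrightarrow Y$ with $\pi\circ f=g\circ\pi$. A \emph{conjugacy} is a birational semiconjugacy.
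\end{defn}

\begin{defn}[Exceptional and fibred systems]
A polarised system $(X,f)$ is \emph{exceptional} if the ramification divisor of $f$ has the form $R_f=f^*\Delta-\Delta$ for a $\bQ$-Weil divisor $\Delta$. A system $(X,f)$ is \emph{fibred} if $f$ descends along a dominant rational map $X\dashrightarrow B$ with $0<\dim B<\dim X$. It is \emph{virtually fibred} if it receives a semiconjugacy from a fibred system.
\end{defn}

\begin{thm}[Finiteness of semiconjugacies]\label{thm:main}
Let $(X,f)$ be a polarised system that is neither exceptional nor virtually fibred.
\begin{enumerate}
\item\label{it:to} There are finitely many semiconjugacies $\pi_i$ to $(X,f)$ such that every semiconjugacy to $(X,f)$ equals $f^k\circ\pi_i\circ\iota$, for some $i$, some $k\geq0$ and a conjugacy $\iota$.
\item\label{it:from} There are finitely many semiconjugacies $\rho_j$ from $(X,f)$ such that every semiconjugacy from $(X,f)$ equals $\iota\circ\rho_j\circ f^k$, for some $j$, some $k\geq0$ and a conjugacy $\iota$.
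\end{enumerate}
\end{thm}

\begin{rem}[On the hypotheses]
A system is exceptional when $f$ is crepant for a pair $(X,\Delta)$. The coefficients of $\Delta$ are then automatically standard, and $f$ is post-critically finite; see Lemma~\ref{lem:standard}. On $\bP^1$ these are the maps with parabolic orbifold, that is, the power, Chebyshev and Latt\`es maps. Section~\ref{sec:ex} shows that neither hypothesis can be omitted, and that both hold for a very general endomorphism of $\bP^n$.
\end{rem}

\subsection{Isogeny classes, commuting maps and correspondences}

Call two systems \emph{isogenous} if a third one admits semiconjugacies to both.

\begin{cor}[Finiteness of the isogeny class]\label{cor:isog}
In the setting of Theorem~\ref{thm:main}, only finitely many systems are isogenous to $(X,f)$, up to conjugacy.
\end{cor}

Dinh and Sibony studied commuting endomorphisms of $\bP^n$ whose degrees are multiplicatively independent, \cite{DS02}. Kaufmann treated dependent degrees on $\bP^2$, \cite{Kau18}. The next statement needs no condition on the degrees, and the second map may have points of indeterminacy.

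\begin{cor}[Commuting maps]\label{cor:comm}
In the setting of Theorem~\ref{thm:main}, there are finitely many dominant rational maps $g_i$ commuting with $f$ such that every dominant rational map $g$ commuting with $f$ is of the form $g_i\circ f^k$. Any such $g$ satisfies $g^r=f^s$ for some $r\geq1$ and $s\geq0$.
\end{cor}

Invariant curves in $\bP^1\times\bP^1$ are described in \cite{MS14,Pak23}. In higher dimension we obtain the following.

\begin{cor}[Invariant correspondences]\label{cor:corr}
Let $(X,f)$ and $(Y,g)$ be $n$-dimensional systems as in Theorem~\ref{thm:main}. Consider the irreducible, $n$-dimensional, $(f\times g)$-invariant subvarieties of $X\times Y$ that dominate both factors. There are finitely many of them, say $\Gamma_1,\dots,\Gamma_r$, such that all others are of the form $(f^a\times g^b)(\Gamma_i)$ with $a,b\geq0$.
\end{cor}

\subsection{Characterisation of Latt\`es maps}

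A polarised system is \emph{Latt\`es} if it receives a semiconjugacy that is a finite morphism from an Abelian variety. Quotients of Abelian varieties were characterised in terms of polarised endomorphisms by Nakayama--Zhang and Greb--Kebekus--Peternell, \cite{NZ10,GKP16}. Together with their result, Theorem~\ref{thm:main} gives an exact criterion.

\begin{cor}[Characterisation of Latt\`es maps]\label{cor:lattes}
Let $(X,f)$ be a polarised system that is not virtually fibred. Assume that $X$ is $\bQ$-factorial and that no closed subset $\emptyset\neq W\subsetneq X$ satisfies $f^{-1}(W)=W$. Then Assertion~\eqref{it:to} of Theorem~\ref{thm:main} fails if and only if $(X,f)$ is Latt\`es.
\end{cor}

\subsection{Method and plan of the paper}

If finiteness fails, we construct an infinite tower of covers and study its limiting branch divisor. The factorisation of a semiconjugacy into a twist and a primitive part, and the use of orbifolds along chains of Cartesian squares, are taken from Pakovich, \cite{Pak16,Pak20}. On $\bP^1$ one then concludes with the list of orbifolds of non-negative Euler characteristic. We replace that list by two ways of producing invariant fibrations. The first starts from infinitely many invariant divisors, in the spirit of \cite{Can10,BRS10}. The second combines bend and break with a version of the Campana--Koll\'ar quotient, \cite{Cam94,Kol93}, for towers that need not be Galois.

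Section~\ref{sec:two} states the two results from which Theorem~\ref{thm:main} is deduced. Part~\ref{part:1} constructs the fibrations. Part~\ref{part:2} contains the proofs and the examples.

\section{Two finiteness results for function fields}\label{sec:two}

Given a system $(X,f)$, write $K=\bC(X)$ and $\sigma=f^*:K\to K$. All fields contain $\bC$, and all homomorphisms are $\bC$-linear. A subfield $L\subseteq K$ is \emph{invariant} if $\sigma L\subseteq L$. Thus $(X,f)$ is fibred if and only if some invariant subfield has transcendence degree strictly between $0$ and $\dim X$. Semiconjugacies from $(X,f)$ correspond to invariant subfields of finite index. Semiconjugacies to $(X,f)$ correspond to finite extensions of $K$ with an extension of $\sigma$, which we denote by the same letter.

\begin{defn}[Primitive extensions and lattices]
Let $L\subseteq K$ be an invariant subfield of finite index. The extension $K/L$ is \emph{primitive} if $K=L\cdot\sigma K$. The field $L$ is a \emph{lattice} in $K$ if $\sigma^NK\subseteq L$ for some $N$. A lattice is \emph{reduced} if it is not contained in $\sigma K$.
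\end{defn}

Fix an algebraic closure $\overline K$ and extend $\sigma$ to an automorphism of it. A finite Galois extension $N/K$ is called \emph{primitive} if $N=K\cdot\sigma N$. This does not depend on the extension chosen, since any two differ by precomposition with an element of $\Gal(\overline K/K)$. A compositum of two primitive Galois extensions is primitive.

\begin{thm}[Existence of a maximal primitive cover]\label{thm:cover}
If a polarised system $(X,f)$ is neither exceptional nor fibred, then the union of all primitive Galois extensions of $K$ is a finite extension $\widetilde K$ of $K$.
\end{thm}

\begin{thm}[Finiteness of twists]\label{thm:lattice}
If a polarised system $(X,f)$ is neither exceptional nor fibred, then $K$ contains only finitely many reduced lattices.
\end{thm}

\begin{rem}[Ritt twists]\label{rem:twist}
If a lattice $L$ lies in $\sigma K$, then $\sigma^{-1}L$ is a lattice of smaller index. Every lattice is therefore of the form $\sigma^kL'$ with $L'$ reduced. Repeatedly replacing a decomposition $f=V\circ U$ by $U\circ V$ produces lattices. By Theorem~\ref{thm:lattice}, this process leads to only finitely many conjugacy classes; compare \cite{Pak19} for $\bP^1$.
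\end{rem}

\part{Constructing invariant fibrations}\label{part:1}

\section{Conventions and elementary facts}

\subsection{Divisors}

From now on $(X,f)$ is a polarised system of dimension $n$, with $f^*H\sim qH$. The morphism $f$ is finite of degree $q^n$. A \emph{divisor} is a Weil divisor with rational coefficients. For a finite surjective morphism $p$ of normal varieties, $e_p(D)$ is the ramification index along a prime divisor $D$ of the source, and $R_p=\sum(e_p(D)-1)D$. Pull-back under $p$ is defined for all divisors.

Put $\deg G=G\cdot H^{n-1}$, so that $\deg f^*G=q\deg G$. For any divisor $\Delta$, set
$$
E_f(\Delta):=R_f+\Delta-f^*\Delta .
$$
The system is exceptional if and only if $E_f(\Delta)=0$ for some $\Delta$. Since $K_X\sim f^*K_X+R_f$, we have
\begin{equation}\label{eq:degE}
\deg E_f(\Delta)=(1-q)\deg(K_X+\Delta).
\end{equation}

Let $M/K$ be a finite extension to which $\sigma$ extends, and let $\pi:Z\to X$ be the normalisation of $X$ in $M$. As $Z$ is normal and $\pi$ is finite, the induced self-map $h$ of $Z$ is a morphism. It is polarised by $\pi^*H$. We call such a map $\pi:(Z,h)\to(X,f)$ a \emph{finite semiconjugacy}. The chain rule $R_h+h^*R_\pi=R_\pi+\pi^*R_f$ gives
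\begin{equation}\label{eq:pullE}
E_h(\pi^*\Delta-R_\pi)=\pi^*E_f(\Delta).
\end{equation}

\begin{lem}[Totally invariant divisors]\label{lem:S}
Only finitely many prime divisors have finite backward orbit. If $S$ denotes their sum, then $f^{-1}(S)=S$, and $E_f(S)$ is the part of $R_f$ that is not supported on $S$. Each component $D$ of $S$ satisfies $(f^k)^*D=q^kD$ for some $k\geq1$.
\end{lem}
\begin{proof}
Let $O$ be a finite backward orbit. The preimage sets of its members are non-empty, pairwise disjoint and contained in $O$. Hence they are singletons and $f$ permutes $O$. For $D\in O$ and suitable $k$ we get $(f^k)^*D=eD$, and $e=q^k$ by taking degrees. In particular, the cycle $O$ contains a component of $R_f$. All assertions follow.
\end{proof}

\begin{lem}[Coefficients of an invariant boundary]\label{lem:standard}
If $E_f(\Delta)=0$, then every coefficient of $\Delta$ equals $1$ or $1-1/m$ for an integer $m\geq1$. The components of $\Delta$ and of $R_f$ are mapped to components of $\Delta$.
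\end{lem}
\begin{proof}
Write $\Delta=\sum(1-a(D))D$. The hypothesis reads $a(D)=e_f(D)\,a(fD)$. If $D\subseteq S$, then $a(D)=q^ka(D)$, so $a(D)=0$. Otherwise $D=f^kD'$ for some $D'$ with $a(D')=1$, and $a(D)=1/e_{f^k}(D')$. The last assertion follows from the same relation.
\end{proof}

\subsection{Primitive extensions}

\begin{lem}[Factorisation and Galois closure]\label{lem:fact}
Let $(M,\sigma)$ be the function field of a system, and let $L\subseteq M$ be invariant and of finite index.
\begin{enumerate}
\item\label{it:f1} For $k\gg0$ the field $M'=L\cdot\sigma^kM$ is independent of $k$. It is a lattice in $M$, and $M'/L$ is primitive.
\item\label{it:f2} Assume that $M/L$ is primitive, and extend $\sigma$ to $\overline M$. Then the Galois closure $N$ of $M/L$ satisfies $N=L\cdot\sigma N$. Each element of $\Gal(N/L)$ preserves all fields $\sigma^kN$ and commutes with a positive power of $\sigma$.
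\end{enumerate}
\end{lem}
\begin{proof}
The fields $L\cdot\sigma^kM$ decrease and contain $L$. They therefore stabilise, which proves \eqref{it:f1}.

In \eqref{it:f2} we have $[M:L]=[\sigma M:\sigma L]$, so that $M=L\otimes_{\sigma L}\sigma M$. The $\sigma L$-embeddings of $\sigma M$ into $\overline M$ thus correspond bijectively to the $L$-embeddings of $M$. Taking the composita of their images gives $N=L\cdot\sigma N$. An element $\gamma\in\Gal(N/L)$ fixes $\sigma^kL$, and so preserves the normal extension $\sigma^kN$ of this field. The homomorphism $\gamma\mapsto\sigma^{-1}\gamma\sigma$ of $\Gal(N/L)$ to itself is injective, because $N=L\cdot\sigma N$. Some power of it is therefore the identity.
\end{proof}

\begin{lem}[Invariance of exceptionality]\label{lem:exc}
If $\pi:(Z,h)\to(X,f)$ is a finite semiconjugacy, then $h$ is exceptional if and only if $f$ is.
\end{lem}
\begin{proof}
If $f$ is exceptional, then so is $h$, by \eqref{eq:pullE}. Assume conversely that $h$ is exceptional. Put $M=\bC(Z)$ and let $Z'$ be the normalisation of $X$ in the field $M'=K\cdot\sigma^kM$ of Lemma~\ref{lem:fact}. The embedding $\sigma^k:M\to M'$ defines a finite semiconjugacy $Z'\to Z$, so the system on $Z'$ is exceptional. We may therefore assume that $M/K$ is primitive.

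In that case $\Nm_{M/K}\circ\,\sigma=\sigma\circ\Nm_{M/K}$. Hence $\pi_*h^*G=f^*\pi_*G$ for principal divisors $G$. The same then holds for all $G$, as any integral divisor agrees with a principal one along finitely many given prime divisors. If $E_h(\Delta)=0$, the chain rule gives $\pi^*R_f=h^*\Delta'-\Delta'$ with $\Delta'=\Delta+R_\pi$. Pushing forward, we find $E_f(\pi_*\Delta'/\deg\pi)=0$.
\end{proof}

\section{Invariant spaces of divisors}\label{sec:div}

Throughout this section, $(X,f)$ is neither exceptional nor fibred.

\begin{lem}\label{lem:units}
The group $\Cl(X)$ is finitely generated. Every rational function whose divisor is supported on $S$ is constant.
\end{lem}
\begin{proof}
The divisor $E_f(S)$ is effective and non-zero, so $\deg(K_X+S)<0$ by \eqref{eq:degE}. Consequently, no non-zero rational $n$-form $\omega$ satisfies $\divi\omega+S\geq0$.

The function field of the Albanese image of a smooth model of $X$ is invariant, by the universal property. If it had transcendence degree $n$, the smooth model would carry a non-zero holomorphic $n$-form. As $f$ is not fibred, the Albanese variety must be a point. So $\Cl(X)$ is a quotient of a N\'eron--Severi group.

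The functions with divisor supported on $S$ also generate an invariant field. If this field is not $\bC$, then there are $n$ algebraically independent functions $\varphi_i$ of this kind, and $\omega=\bigwedge_i d\varphi_i/\varphi_i$ gives a contradiction.
\end{proof}

\begin{lem}[Automorphisms with many semi-invariants]\label{lem:semi}
Let $\cD$ be an infinite-dimensional $\bQ$-vector space of divisors with $f^*\cD\subseteq\cD$. Put $\Phi=\{\varphi\in K^*\mid\divi\varphi\in\cD\}$ and $F=\bC(\Phi)$. Then $[K:F]<\infty$, and the group
$$
\Lambda=\{\tau\in\Aut(F)\mid\tau\varphi\in\bC^*\varphi\text{ for all }\varphi\in\Phi\}
$$
is finite.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:units}, the group $\Phi/\bC^*$ has infinite rank. Since $\sigma\Phi\subseteq\Phi$, the field $F\neq\bC$ is invariant. It therefore has finite index in $K$.

Choose generators $\varphi_1,\dots,\varphi_r\in\Phi$ of $F$ that span a subgroup of rank greater than $n$ in $\Phi/\bC^*$. They map $X$ onto a dense subset of an $n$-dimensional closed subvariety $W\subseteq(\bC^*)^r$ with function field $F$. The group $\Lambda$ acts through translations that stabilise $W$. By the choice of the $\varphi_i$, the variety $W$ is not a translate of a subtorus. Its quotient by its stabiliser thus has positive dimension, and $F^\Lambda\neq\bC$.

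Each $\tau\in\Lambda$ preserves $\sigma F=\bC(\sigma\Phi)$, and $\sigma^{-1}\tau\sigma$ again lies in $\Lambda$. It follows that $F^\Lambda$ is invariant. It therefore has finite index in $F$, and $\Lambda$ is finite.
\end{proof}

\begin{prop}[Divisors that descend to large quotients]\label{prop:descent}
Let $\rho_j:(X,f)\to(X_j,f_j)$ be finite semiconjugacies of unbounded degree. Let $\cD$ be the space of those divisors on $X$ that are pulled back from $X_j$ for every $j$. Then $\cD$ is finite-dimensional and contains no divisor of the form $E_f(\Delta)$.
\end{prop}
\begin{proof}
We have $f^*\cD\subseteq\cD$. Suppose that $\dim\cD=\infty$, and use the notation of Lemma~\ref{lem:semi}. Put $L_j=\bC(X_j)$ and $d_j=\deg\rho_j$. For $\varphi\in\Phi$, the functions $\varphi^{d_j}$ and $\Nm_{K/L_j}\varphi$ have the same divisor on $X$, so $\varphi^{d_j}\in L_j$. Hence $FL_j/L_j$ is a Kummer extension whose Galois group embeds into $\Lambda$. This gives $d_j\leq[K:F]\cdot\#\Lambda$, a contradiction.

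If $f^*G=G$, then the positive and negative parts of $G$ are both fixed by $f^*$, and they vanish for reasons of degree. So $f^*-1$ is injective, hence bijective on $\cD$. If $E_f(\Delta)$ were in $\cD$, we could write it as $f^*G-G$, and $E_f(\Delta+G)$ would be zero.
\end{proof}

\begin{prop}[Finiteness of birational symmetries]\label{prop:sym}
The group $\cG(K)$ of automorphisms of $K$ that commute with a positive power of $\sigma$ and preserve all fields $\sigma^kK$ is finite.
\end{prop}
\begin{proof}
Regard the set $\cP$ of prime divisors of $X$ as a set of valuation rings of $K$. Since $f$ is finite, a valuation ring $A$ belongs to $\cP$ if and only if $\sigma^{-1}(A)$ does. Let $\gamma\in\cG(K)$ commute with $\sigma^m$. The set $\cP\setminus\gamma\cP$ is finite, because $\gamma$ is a birational map of $X$. It is also closed under taking preimages by $f^m$, so it consists of components of $S$. The same applies to $\gamma^{-1}$. Finiteness of the backward orbit under $f^m$ is preserved by $\gamma$. Thus $\gamma$ permutes the prime divisors that do not lie in $S$.

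As $\gamma$ preserves $\sigma^kK$, this permutation preserves the indices $e_{f^k}$. Let $\cD$ be the span of all $R_{f^k}$ and of the components of $S$. It is stable under $f^*$, since $f^*R_{f^k}=R_{f^{k+1}}-R_f$. Because $E_f(S)\neq0$, some component of $R_f$ has infinite backward orbit, so $\dim\cD=\infty$.

Take $\Phi$, $F$ and $\Lambda$ as in Lemma~\ref{lem:semi}. For $\varphi\in\Phi$, the divisor of $\gamma\varphi/\varphi$ is supported on $S$, and the quotient is constant by Lemma~\ref{lem:units}. Restriction to $F$ therefore defines a homomorphism $\cG(K)\to\Lambda$. Its kernel lies in the finite group $\Aut(K/F)$.
\end{proof}

\section{Towers with negative canonical degree}\label{sec:tower}

\begin{prop}[Invariant fibration of a negative tower]\label{prop:tower}
Let $(X,f)$ be a polarised system. Let $K=M_0\subseteq M_1\subseteq\cdots$ be finite extensions whose union $T$ has infinite degree over $K$. Denote by $Z_i$ the normalisation of $X$ in $M_i$, and by $H_i$ the pull-back of $H$. Assume the following.
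\begin{enumerate}
\item The map $\sigma$ extends to an endomorphism of $T$ with $[T:\sigma T]<\infty$.
\item There is $c>0$ such that $K_{Z_i}\cdot H_i^{n-1}\leq-cH_i^n$ for all $i$.
\end{enumerate}
Then there is a finitely generated subfield $F\subseteq T$ with $\sigma F\subseteq F$ and $0<\trdeg F<n$. If $T/K$ is Galois, we may take $F\subseteq K$.
\end{prop}

We use the following form of bend and break.

\begin{fact}[\protect{\cite[Thm.~5]{MM86}, \cite[Thm.~II.5.8]{Kol96}}]\label{fact:MM}
Let $Z$ be a normal projective variety, $A$ an ample divisor, and $C\subseteq Z_{\rm reg}$ a smooth projective curve with $K_Z\cdot C<0$. Then every point of $C$ lies on a rational curve of $A$-degree at most $2\dim Z\cdot(A\cdot C)/(-K_Z\cdot C)$.\qed
\end{fact}

The proof of Proposition~\ref{prop:tower} takes three steps.

\subsection*{Step 1: A rational curve that lifts to the whole tower}

Let $\cH_i$ be the scheme of non-constant morphisms $\bP^1\to Z_i$ of $H_i$-degree at most $2n/c$. It is of finite type. Applying Fact~\ref{fact:MM} to general complete intersection curves, we see that the evaluation map $\bP^1\times\cH_i\to Z_i$ is dominant.

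The images of the $\cH_i$ in $\cH_0$ form a decreasing sequence of constructible sets, and their closures stabilise. Choose a component of the stable closure whose evaluation map dominates $X$. Its generic point lies in the image of every $\cH_i$. Let $k_1$ be an algebraic closure of the residue field of this point. We obtain an embedding $K\subseteq k_1(s)$ with $K\not\subseteq k_1$, which extends to every $M_i$. There are only finitely many extensions at each level, so the embedding extends to $T$.

\subsection*{Step 2: The largest subvariety over which the tower is finite}

View $T$ as a subfield of $k_1(s)$, and choose an algebraically closed field $\Omega$ of infinite transcendence degree over $k_1(s)$. The inclusion $K\subseteq\Omega$ defines a point $x\in X(\Omega)$. For an algebraically closed subfield $k\subseteq\Omega$ of finite transcendence degree over $\bC$, let $V_k\subseteq X_\Omega$ be the locus of $x$ over $k$, that is, the smallest closed subset defined over $k$ that contains $x$. It is irreducible of dimension $\trdeg_kKk$. Call $k$ \emph{admissible} if $[Tk:Kk]<\infty$.

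The field $k_1$ is admissible, with $\dim V_{k_1}=1$. If $\dim V_k=n$, then $T$ and $k$ are linearly disjoint over $\bC$, so $k$ is not admissible. Choose an admissible $k$ for which $r=\dim V_k$ is maximal. Then $0<r<n$.

\begin{claim}\label{claim:max}
Every admissible field $k'$ satisfies $V_{k'}\subseteq V_k$.
\end{claim}
\begin{proof}
Choose $M=M_i$ with $T\subseteq Mk$ and $T\subseteq Mk'$. Choose a finitely generated subfield $k_0'\subseteq k'$, with algebraic closure $k'$, such that $Mk_0'$ is a regular extension of $k_0'$. Then $Mk'/Mk_0'$ is Galois with group $\Gal(k'/k_0')$. Hence $Tk_0'=Mk''$ for an intermediate field $k_0'\subseteq k''\subseteq k'$. Note that $k''\subseteq Tk_0'\subseteq kMk_0'$.

Let $\alpha$ be an automorphism of $\Omega$ over $k'$ such that $\alpha(K)k'$ and $kk'$ are algebraically independent over $k'$. We have
$$
\alpha(T)\subseteq\alpha(M)\,k''\subseteq k\cdot M\cdot k_0'\cdot\alpha(M),
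$$
and the field on the right is finitely generated over $k$. The algebraic extension $\alpha(T)k/\alpha(K)k$ is therefore finite. In other words, $\alpha^{-1}k$ is admissible. By maximality of $r$, the locus $V'$ of $\alpha(x)$ over $k$ has dimension at most $r$.

By the choice of $\alpha$, the locus of $\alpha(x)$ over the algebraic closure of $kk'$ is $V_{k'}$. Thus $V_{k'}\subseteq V'$. In particular $x\in V'$, so that $V_k\subseteq V'$. Comparing dimensions gives $V'=V_k$.
\end{proof}

\subsection*{Step 3: Invariance}

By Claim~\ref{claim:max}, the variety $V:=V_k$ does not depend on the choice of $k$. Let $F$ be its smallest field of definition, which is finitely generated over $\bC$. An automorphism of $\Omega$ over $K$ that preserves $T$ fixes $x$ and permutes the admissible fields. It therefore preserves $V$ and fixes $F$ pointwise. Consequently $F\subseteq T$, and $F\subseteq K$ if $T/K$ is Galois. Since $KF$ is algebraic over $K$ and has transcendence degree $r$ over $F$, we get $\trdeg F=n-r$.

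Extend $\sigma:T\to T$ to an automorphism $\beta$ of $\Omega$. Then $\beta(x)=f(x)$. Both $[T:\sigma T]$ and $[K:\sigma K]$ are finite, so $\beta k$ is admissible. The variety $\beta(V)$ is the locus of $f(x)$ over $\beta k$, which is $f(V_{\beta k})$. As $f$ is finite, $V_{\beta k}$ has dimension $r$ and hence equals $V$. So $\beta(V)=f(V)$. The smallest field of definition of the left side is $\sigma F$, and the right side is defined over $F$. This shows $\sigma F\subseteq F$ and proves Proposition~\ref{prop:tower}.\qed

\part{Finiteness theorems}\label{part:2}

\section{Proof of Theorem~\ref*{thm:cover}}

Suppose that the theorem is false. Then there is a strictly increasing sequence $K=N_0\subset N_1\subset\cdots$ of primitive Galois extensions. Its union satisfies $T=K\cdot\sigma T$, so $[T:\sigma T]\leq q^n$. Let $\pi_i:(Z_i,h_i)\to(X,f)$ be the associated finite semiconjugacies. As $\pi_i$ is Galois, $R_{\pi_i}=\pi_i^*\Delta_i$ for a divisor $\Delta_i$ with coefficients of the form $1-1/m$. These divisors increase with $i$.

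By \eqref{eq:pullE} we have $\pi_i^*E_f(\Delta_i)=R_{h_i}\geq0$. Hence $\deg(K_X+\Delta_i)\leq0$, by \eqref{eq:degE}. Every component of $\Delta_i$ contributes at least $1/2$ to its degree. The supports therefore stabilise, and the $\Delta_i$ converge to a divisor $\Delta$ with rational coefficients.

The divisor $E_f(\Delta)$ is effective, and it is non-zero because $f$ is not exceptional. Thus $\deg(K_X+\Delta)=-cH^n$ for some $c>0$. With $H_i=\pi_i^*H$, it follows that
$$
K_{Z_i}\cdot H_i^{n-1}=\deg\pi_i\cdot\deg(K_X+\Delta_i)\leq-cH_i^n .
$$
Proposition~\ref{prop:tower} shows that $f$ is fibred, a contradiction.\qed

\section{Proof of Theorem~\ref*{thm:lattice}}

Suppose that there are infinitely many reduced lattices. We work inside the direct limit $K^\infty=\bigcup_k\sigma^{-k}K$, on which $\sigma$ is bijective.

\subsection*{Step 1: An infinite chain of Cartesian squares}

For each $i$, only finitely many fields lie between $\sigma^iK$ and $K$. We can therefore choose fields $K=L_0\supseteq L_1\supseteq\cdots$ inductively so that, for every $m$, infinitely many reduced lattices $L$ satisfy $L\cdot\sigma^iK=L_i$ for all $i\leq m$. This description gives
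\begin{equation}\label{eq:chain}
\sigma L_i\subseteq L_{i+1}\subseteq L_i\quad\text{and}\quad L_{i+1}=L_{i+2}\cdot\sigma L_i .
\end{equation}
Put $u_i=[L_i:L_{i+1}]$. Since $\sigma L_{i+1}\subseteq L_{i+2}$, the second relation implies $u_{i+1}\leq u_i$. Reducedness gives $u_0<q^n$.

We also have $u_i>1$ for all $i$. Indeed, if a lattice $L$ satisfies $L\cdot\sigma^iK=L\cdot\sigma^{i+1}K$, then applying $\sigma$ and adjoining $L$ shows that the sequence $L\cdot\sigma^mK$ is constant for $m\geq i$. Its eventual value is $L$. So $u_i=1$ would force infinitely many distinct lattices to equal $L_i$.

Let $X_i$ be the normalisation of $X$ in the extension $\sigma^i:K\to L_i$, with its polarised endomorphism $f_i$. The system $(X_i,f_i)$ is not exceptional, by Lemma~\ref{lem:exc}. It is not fibred, since $L_i\subseteq K$. After discarding finitely many terms and renaming the first remaining system $(X,f)$, we may assume that $u_i=u$ is constant, with $1<u<q^n$. Only this fact and \eqref{eq:chain} are used below, so each argument applies to every tail of the chain.

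The inclusion $L_{i+1}\subseteq L_i$ and the map $\sigma:L_i\to L_{i+1}$ define finite morphisms $U_i$ and $V_i$, of degrees $u>1$ and $q^n/u>1$. They satisfy $f_i=V_i\circ U_i$ and fit into a diagram
$$
\xymatrix{
X_{i+1}\ar[r]^{U_{i+1}}\ar[d]_{V_i} & X_{i+2}\ar[d]^{V_{i+1}}\\
X_i\ar[r]_{U_i} & X_{i+1}.
}
$$
By \eqref{eq:chain} and the constancy of $u_i$, this square is Cartesian on function fields. Write
$$
\rho_j=U_{j-1}\circ\cdots\circ U_0:X\to X_j,\qquad
V_{j,i}=V_j\circ\cdots\circ V_{j+i-1}:X_{j+i}\to X_j .
$$
Then $f^j=V_{0,j}\circ\rho_j$, and $V_{j,i}$ is the normalised base change of $V_{j+1,i}$ along $U_j$.

For a prime divisor $D$ on $X_j$, let $\nu_{j,i}(D)$ be the least common multiple of the ramification indices of $V_{j,i}$ over $D$. This is the order of the local monodromy around $D$. It is non-decreasing in $i$, and we denote its limit by $\nu_j(D)\in\{1,2,\dots,\infty\}$. A base change with ramification index $e$ replaces the local monodromy by its $e$-th power. Therefore
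\begin{equation}\label{eq:abh}
\nu_{j,i}(D)=\frac{\nu_{j+1,i}(U_jD)}{\gcd\bigl(\nu_{j+1,i}(U_jD),\,e_{U_j}(D)\bigr)} .
\end{equation}
The same formula, with $\rho_j$ in place of $U_j$, expresses $\nu_{0,i}$ in terms of $\nu_{j,i}$.

\subsection*{Step 2: The vertical towers have finitely many branch divisors}

\begin{claim}
For each $j$, only finitely many prime divisors $D$ satisfy $\nu_j(D)>1$.
\end{claim}
\begin{proof}
It suffices to treat $j=0$. Suppose that there are infinitely many such $D$. Each is a branch divisor of an iterate of $f$. So there is a component $C$ of $R_f$, with infinite forward orbit, such that $\nu_0(f^kC)>1$ for infinitely many $k$.

For a given component $C'$ of $R_f$, at most one integer $l\geq0$ has the property that $f^jC'=f^{j+l}C$ for some $j$. Take $k$ larger than all these finitely many integers $l$, and such that $D=f^kC$ satisfies $\nu_{0,i}(D)>1$ for some $i$.

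Let $\Sigma_j$ be the set of prime divisors $D'$ on $X$ with $\rho_jD'=\rho_jD$. Any $D'\in\Sigma_j$ satisfies $f^jD'=f^jD$. If $\rho_j$ were ramified along $D'$, then some $f^mD'$ with $m\geq0$ would be a component $C'$ of $R_f$. We would get $f^jC'=f^{j+m+k}C$, contrary to the choice of $k$. So $\rho_j$ is unramified along all members of $\Sigma_j$, and \eqref{eq:abh} gives
$$
\nu_{0,i}(D')=\nu_{j,i}(\rho_jD)=\nu_{0,i}(D)>1\quad\text{for all }D'\in\Sigma_j .
$$
The sets $\Sigma_j$ thus increase inside the finite set of branch divisors of $V_{0,i}$. They stabilise. The sum of the members of the stable set equals $\rho_j^*(\rho_jD)$ for all large $j$, and is therefore pulled back from every $X_j$. It contains $D$, for which there are infinitely many choices. Since $\deg\rho_j=u^j$, this contradicts Proposition~\ref{prop:descent}.
\end{proof}

We can now define divisors and rational numbers
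$$
\Delta_j=\sum_D\Bigl(1-\frac1{\nu_j(D)}\Bigr)D,\qquad\kappa_j=\deg\rho_j^*(K_{X_j}+\Delta_j),
$$
with the convention $1/\infty=0$.

\subsection*{Step 3: The numbers $\kappa_j$ are non-negative}

The system $(X_j,f_j)$ is polarised by $H_j=V_{0,j}^*H$, and $\rho_j^*H_j\sim q^jH$. If $\kappa_j<0$, then $(K_{X_j}+\Delta_j)\cdot H_j^{n-1}=-cH_j^n$ for some $c>0$. The definition of $\Delta_j$ gives $R_{V_{j,i}}\leq V_{j,i}^*\Delta_j$. Hence
$$
K_{X_{j+i}}\cdot H_{j+i}^{n-1}\leq-cH_{j+i}^n\quad\text{for all }i .
$$
The tower $(V_{j,i})_i$ corresponds to the infinite extension $T=\bigcup_i\sigma^{-i}L_{j+i}$ of $L_j$. We have $\sigma T=\bigcup_i\sigma^{-i}L_{j+i+1}$, so $\sigma T\subseteq T$ and $[T:\sigma T]\leq u$. Let $F\subseteq T$ be the field given by Proposition~\ref{prop:tower}. It is finitely generated, so $\sigma^NF\subseteq K$ for $N\gg0$. This invariant subfield shows that $f$ is fibred, a contradiction. Thus $\kappa_j\geq0$ for all $j$.

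\subsection*{Step 4: The horizontal maps are eventually crepant}

Consider $A_j=R_{U_j}+\Delta_j-U_j^*\Delta_{j+1}$. Its coefficient along a prime divisor $D$ of $X_j$ is
$$
\frac{e_{U_j}(D)}{\nu_{j+1}(U_jD)}-\frac1{\nu_j(D)},
$$
which is non-negative by \eqref{eq:abh}. We have $\deg\rho_j^*A_j=\kappa_j-\kappa_{j+1}$. By Step~3, the sum of these degrees is finite.

For a prime divisor $D$ on $X$, put $b_j(D)=e_{\rho_j}(D)/\nu_j(\rho_jD)$. The coefficient of $\rho_j^*A_j$ along $D$ is $b_{j+1}(D)-b_j(D)$. Formula \eqref{eq:abh} for $\rho_j$ shows that $b_j(D)=0$ if $\nu_0(D)=\infty$, and that $\nu_0(D)\,b_j(D)\in\bZ$ otherwise. By Step~2, the function $\nu_0$ takes only finitely many values. The effective divisors $\rho_j^*A_j$ thus have a common denominator. It follows that $A_j=0$ for all $j\geq j_0$, say.

For these $j$ we have $\Delta_j=U_j^*\Delta_{j+1}-R_{U_j}$, and \eqref{eq:pullE} yields
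$$
E_{f_j}(\Delta_j)=U_j^*E_{f_{j+1}}(\Delta_{j+1}).
$$
So $E_{f_{j_0}}(\Delta_{j_0})$ is pulled back from every $X_j$ with $j\geq j_0$. This contradicts Proposition~\ref{prop:descent}, applied to $(X_{j_0},f_{j_0})$, and proves Theorem~\ref{thm:lattice}.\qed

\section{Proof of Theorem~\ref*{thm:main} and of its corollaries}

If $(X,f)$ satisfies the hypotheses of Theorem~\ref{thm:main}, then so does the source of any finite semiconjugacy to $(X,f)$. This follows from Lemma~\ref{lem:exc} and from the definition of ``virtually fibred''. The observation applies in particular to any lattice $L\subseteq K$, viewed as an extension of $K$ through $\sigma^N$.

\subsection{Proof of Theorem~\ref*{thm:main}}

\subsubsection*{Step 1: Semiconjugacies to $f$}

Let $(M,\sigma)$ be a finite extension of $(K,\sigma)$, and let $M'=K\cdot\sigma^NM$ be as in Lemma~\ref{lem:fact}. The Galois closure of $M'/K$ is primitive, so $M'$ embeds over $K$ into the field $\widetilde K$ of Theorem~\ref{thm:cover}. The map $\sigma$ has only finitely many extensions to any given finite extension of $K$. So there are finitely many possibilities for $(M',\sigma)$, and we may fix one.

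Since $\sigma^NM$ is a lattice in $M'$, we can regard $M$ as a subfield of $(M')^\infty$. By Theorem~\ref{thm:lattice} and Remark~\ref{rem:twist}, we have $M=\sigma^{-m}L$, where $m\in\bZ$ and $L$ is one of finitely many reduced lattices in $M'$. Let $m_L$ be the least integer for which $M_L:=\sigma^{-m_L}L$ contains $M'$. Then $k=m-m_L\geq0$. The isomorphism $\sigma^k:M\to M_L$ turns the inclusion $K\subseteq M$ into the composition of $\sigma^k:K\to K$ with $K\subseteq M_L$. This proves \eqref{it:to}, with the $\pi_i$ given by the extensions $M_L/K$.

\subsubsection*{Step 2: Primitive quotients}

We show that only finitely many invariant subfields $L\subseteq K$ of finite index make $K/L$ primitive. Use the fixed extension of $\sigma$ to $\overline K$, and let $N$ be the Galois closure of $K/L$. By Lemma~\ref{lem:fact} we have $N=L\cdot\sigma N$, and hence $N=K\cdot\sigma N$. So $K\subseteq N\subseteq\widetilde K$, which leaves finitely many choices for $N$. The same lemma gives $\Gal(N/L)\subseteq\cG(N)$. This last group is finite by Proposition~\ref{prop:sym}, so each $N$ comes from finitely many $L$.

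\subsubsection*{Step 3: Semiconjugacies from $f$}

Let $L\subseteq K$ be any invariant subfield of finite index. By Lemma~\ref{lem:fact} and Remark~\ref{rem:twist}, there are $k\geq0$ and a reduced lattice $L'$ such that $\sigma^kL'$ is a primitive extension of $L$. Then $L'$ is a primitive extension of $\sigma^{-k}L$. There are finitely many $L'$ by Theorem~\ref{thm:lattice}. Step~2, applied to each of them, leaves finitely many choices for $\sigma^{-k}L$. This proves \eqref{it:from}.\qed

\subsection{Proof of Corollaries~\ref*{cor:isog}, \ref*{cor:comm} and \ref*{cor:corr}}

By \eqref{it:to}, a system with a semiconjugacy to $(X,f)$ is conjugate to one of finitely many polarised systems $(Z_i,h_i)$, finite over $X$. Applying \eqref{it:from} to each of these gives Corollary~\ref{cor:isog}.

A birational map commuting with $f$ defines an element of $\cG(K)$. By Proposition~\ref{prop:sym}, any system therefore has only finitely many conjugacies to $(X,f)$. If $g$ commutes with $f$, then it is a semiconjugacy from $(X,f)$ to itself, so $g=\iota\circ\rho_j\circ f^k$. The finitely many maps $\iota\circ\rho_j$ that can occur are the $g_i$ of Corollary~\ref{cor:comm}. Among the iterates of $g$, infinitely many involve the same $g_i$. We can thus find $a<b$ and $k\leq l$ with $g^a=g_i\circ f^k$ and $g^b=g_i\circ f^l$. Then $g^{b-a}\circ g^a=f^{l-k}\circ g^a$, and so $g^{b-a}=f^{l-k}$.

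Let $\Gamma$ be as in Corollary~\ref{cor:corr}. Its two projections are semiconjugacies. After a conjugacy $Z_i\dashrightarrow\Gamma$, the first is $f^a\circ\pi_i$. By \eqref{it:from} for $(Z_i,h_i)$, the second is $\iota\circ\rho_j\circ h_i^b=g^b\circ\iota\circ\rho_j$, with finitely many choices for $\rho_j$ and $\iota$. Hence $\Gamma=(f^a\times g^b)(\Gamma')$, where $\Gamma'$ is the closure of the image of $(\pi_i,\iota\circ\rho_j)$.\qed

\subsection{Proof of Corollary~\ref*{cor:lattes}}\label{ssec:lattes}

Let $\pi:(A,h)\to(X,f)$ be a finite semiconjugacy from an Abelian variety. The eigenvalues of the linear part of $h$ have absolute value $\sqrt q$. So $h$ has a fixed point, which we take as the origin. Then $\pi\circ[m]$ is a semiconjugacy of degree $m^{2n}\deg\pi$ for every $m\geq1$. If \eqref{it:to} held, only finitely many primes could divide these degrees.

Assume conversely that \eqref{it:to} fails. By Theorem~\ref{thm:main}, $E_f(\Delta)=0$ for some $\Delta$, whose coefficients are standard by Lemma~\ref{lem:standard}. The rest of the argument is known; compare \cite{MYY24}. We include it for completeness.

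The klt property is \'etale-local, and finite crepant morphisms preserve it in both directions, \cite[Prop.~5.20]{KM98}. The non-klt locus of $(X,\Delta)$ therefore equals its own preimage, and is empty. Put $G=K_X+\Delta$. From $f^*G\sim_{\bQ}G$ we obtain $G\cdot H^{n-1}=0$ and, if $n\geq2$, also $G^2\cdot H^{n-2}=0$. By the Hodge index theorem, $G\equiv0$. A numerically trivial log canonical divisor of a projective klt pair is torsion, \cite[Thm.~4.2]{Amb05}.

Choose a rational $n$-form $\eta\neq0$, an integer $m\geq1$ and $\varphi\in K^*$ such that $\omega=\varphi\,\eta^{\otimes m}$ has divisor $-m\Delta$. The form $f^*\omega$ has the same divisor, so it is a constant multiple of $\omega$. Hence $\sigma\varphi/\varphi$ is an $m$-th power in $K$, and $\sigma$ extends to $K(\varphi^{1/m})$. The resulting finite semiconjugacy $\pi:(Z,h)\to(X,f)$ satisfies $R_\pi=\pi^*\Delta$, and $\varphi^{1/m}\pi^*\eta$ trivialises $K_Z$. So $Z$ is klt with $K_Z\sim0$. It is thus canonical and not uniruled.

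By \cite[Thm.~1.21]{GKP16}, a non-uniruled normal projective variety with a non-isomorphic polarised endomorphism is the image of an Abelian variety under a finite morphism that is \'etale in codimension one. This cover can be chosen so that $h$ lifts to it; see \cite[Lem.~2.12]{NZ10} and \cite[Cor.~8.2]{CMZ20}. Therefore $(X,f)$ is Latt\`es.\qed

\section{Examples and limits of the results}\label{sec:ex}

\subsection{Systems that satisfy the hypotheses}

\begin{prop}[A criterion in terms of periodic subvarieties]\label{prop:crit}
If a polarised system $(X,f)$ is virtually fibred, then it has a periodic subvariety $W$ with $0<\dim W<n$.
\end{prop}
\begin{proof}
Let $(Z,h)\to(X,f)$ be a finite semiconjugacy such that $h$ descends along $p:Z\dashrightarrow B$, with $0<\dim B<n$. The periodic points of a polarised system are Zariski-dense, \cite[Thm.~5.1]{Fak03}. Choose a smooth point $z$, fixed by some $h^k$, near which $p$ is a submersion. Near $z$, the map $p\circ h^k$ is constant on the general fibres of $p$, and by continuity on all of them. So $h^k$ maps the germ of the fibre through $z$ into itself. The image in $X$ of the Zariski closure of this germ is the required subvariety.
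\end{proof}

An exceptional endomorphism of $\bP^n$ has a periodic hypersurface, by Lemma~\ref{lem:standard} and because $\Delta\neq0$. For $n\geq2$, Theorem~\ref{thm:main} therefore applies to every endomorphism of $\bP^n$ of degree at least two whose only periodic subvarieties are points and $\bP^n$ itself. Fakhruddin proved that a very general endomorphism of any such degree has this property, \cite[Thm.~1.2]{Fak14}.

\subsection{Neither hypothesis can be omitted}

Let $A$ be a simple Abelian variety and $f=[2]$. The periodic subvarieties of $f$ are translates of Abelian subvarieties, so $f$ is not virtually fibred, by Proposition~\ref{prop:crit}. The system is exceptional. The maps $[m]$ violate both assertions of Theorem~\ref{thm:main}, by the degree count of Section~\ref{ssec:lattes}.

Next, let $P$ be a polynomial of degree $d\geq2$ with a critical point of infinite orbit. The map $(z,w)\mapsto(z^d,P(w))$ extends to a fibred endomorphism $f$ of $\bP^2$. It is not exceptional, by Lemma~\ref{lem:standard}. For every $m\geq1$, the map $(z,w)\mapsto(z^m,w)$ has degree $m$ and commutes with $f$. Both assertions fail again.

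\subsection{What is not claimed}

We do not determine which virtually fibred systems satisfy the conclusions of Theorem~\ref{thm:main}. The proof also gives no bound for the number of maps $\pi_i$ and $\rho_j$, whereas on $\bP^1$ the results of \cite{Pak20} come with bounds in terms of the degree.

\end{document}
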